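\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\VV}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title{Gaussian asymptotics for Lipschitz functions\\ on marginals of sublinear dimension}
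\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Most marginals of dimension $k=o(n)$ of an isotropic log-concave measure on
$\RR^n$ are asymptotically Gaussian as metric measure spaces. Their concentration
function is Gaussian up to a small relative error, half-spaces are asymptotically
isoperimetric, and the Poincar\'e constant tends to $1$.

Such a marginal can be coupled with a Gaussian vector so that every $1$-Lipschitz
function of either vector is close to a $1$-Lipschitz function of the other. The
condition $k=o(n)$ cannot be relaxed.

The same conclusions hold for sums of independent log-concave vectors, with an
error that does not depend on the dimension.
\end{abstract}

\section{Introduction}\label{S::intr}

Let $X$ be a random vector in $\RR^n$ whose law $\mu$ is log-concave and isotropic
(mean zero, identity covariance). For a subspace $E$ in the Grassmannian
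$G_{n,k}$, let $\pi_E$ be the orthogonal projection onto $E$, and let $\mu_E$ be
the law of $\pi_E X$. We identify $E$ with $\RR^k$ and compare $\mu_E$ with the
standard Gaussian measure $\gamma$.

The central limit problem for convex bodies (Anttila, Ball and Perissinaki
\cite{ABP}) asks whether $\mu_E$ is close to $\gamma$ for most $E$. For $k=1$,
Sodin \cite{So} showed that strong concentration of $|X|$ yields Gaussian
approximation with small {\em relative} error, up to a power of $n$. Klartag
\cite{K1,K2} solved the problem for every $\mu$, in total variation and for
$k \leq n^c$; Eldan and Klartag \cite{EK} obtained pointwise estimates in a
similar range. The variance of $|X|$ is now known to be bounded \cite{KL,ChK}; see
\cite{H,K3} for recent work on the rate of convergence. Finally, the
Kannan--Lov\'asz--Simonovits conjecture has been proved, following a criterion of
Song and Zhang \cite{SZ}; see Bizeul, Klartag and Lehec \cite[Theorem 1.1]{BKL}
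and Balasubramanian and Kasiviswanathan \cite{BK}.

\begin{thm*}[KLS]
There is a universal constant $R$ such that
$\VV_\mu f \leq R^2 \int |\nabla f|^2 d\mu$ for every isotropic log-concave $\mu$
and every locally Lipschitz $f \in L^2(\mu)$.
\end{thm*}

This theorem concerns all Lipschitz functions and all dimensions, but it is
isomorphic in nature: it gives exponential tails, with a non-Gaussian constant. We
ask for which $k$ the behaviour of {\em all Lipschitz functions} on the marginal
becomes exactly Gaussian in the limit.

To make the question precise, let $\phi$ and $\Phi$ be the standard Gaussian
density and distribution function, and let $I = \phi \circ \Phi^{-1}$. Denote by
$A_t$ the $t$-extension of a Borel set $A \subset \RR^k$. The concentration
function and the boundary measure of a probability measure $\nu$ are
\[ \alpha_\nu(t) = \sup_{\nu(A) \geq 1/2} \big(1 - \nu(A_t)\big) \, , \qquad
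   \nu^+(A) = \liminf_{t \to +0} \frac{\nu(A_t) - \nu(A)}{t} \, . \]
According to the Gaussian isoperimetric inequality, $\alpha_\gamma = 1 - \Phi$ and
$\gamma^+(A) \geq I(\gamma(A))$, with equality for half-spaces. Our first result
says that this persists, asymptotically, for marginals of any sublinear dimension.

\begin{thm}\label{conc}
There exist $C, c, c_0 > 0$ with the following property. Let $\mu$ be an isotropic
log-concave measure on $\RR^n$, let $1 \leq k \leq c_0 n$, and set
$\epsilon = (k/n)^c$. Then for every $E \in G_{n,k}$ outside a set of Haar measure
at most $C/\sqrt{n}$ the marginal $\nu = \mu_E$ satisfies
\begin{gather}
\left| \frac{\alpha_\nu(t)}{1 - \Phi(t)} - 1 \right| \leq \epsilon
   \quad \text{for $0 \leq t \leq 1/\epsilon$;} \label{tail} \\
\nu^+(A) \geq (1 - \epsilon) \, I(\nu(A))
   \quad \text{if $|\Phi^{-1}(\nu(A))| \leq 1/\epsilon$;} \label{iso} \\
\VV_\nu f \leq (1 + \epsilon) \int |\nabla f|^2 \, d\nu
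   \quad \text{for locally Lipschitz $f \in L^2(\nu)$.} \label{poin}
\end{gather}
\end{thm}

The second result describes the Lipschitz functions themselves.

\begin{thm}\label{coup}
For the same subspaces $E$ there is a coupling $(Y,G)$ of $\nu = \mu_E$ and
$\gamma$ such that for every $1$-Lipschitz $f : \RR^k \to \RR$ there exists a
$1$-Lipschitz $g : \RR^k \to \RR$ with
\begin{equation}\label{obs}
\EE \, |f(Y) - g(G)| \leq \epsilon \, ,
\end{equation}
and for every $1$-Lipschitz $g$ there exists a $1$-Lipschitz $f$ with (\ref{obs}).
\end{thm}

One coupling serves all the functions. In other words, the observable distance of
Gromov (\cite{G}, see also Shioya \cite{Sh}) between $(E,\mu_E)$ and
$(\RR^k,\gamma)$ tends to zero as $k/n \to 0$. In this metric the central limit
theorem for convex bodies holds for all $k = o(n)$. This range is optimal: for the
product exponential measure and $k$ proportional to $n$, the errors in
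(\ref{tail}) and (\ref{obs}) stay bounded away from zero for {\em every} $E$
(Section~\ref{S::ex}).

\begin{rmk}
We do not determine the optimal exponent $c$. The value that comes from the proof
is small, and for $k=1$ the works cited above are quantitatively better. The point
is the range of $k$, together with the asymptotically exact constants.
\end{rmk}

The proof has two steps, linked by a condition on cumulants. We write $|T|$ for
the Hilbert--Schmidt norm of a tensor $T$. A symmetric tensor $\kappa$ of order
$d = p+q$ may be regarded as an operator from tensors of order $q$ to tensors of
order $p$. Let $\|\kappa\|$ be the largest norm of such an operator, over all
$p, q \geq 1$ with $p+q=d$. For a log-concave measure $\nu$ put
\[ \Lambda(z) = \log \int e^{\la z, x \ra} d\nu(x) \, , \qquad
   \kappa_d = \kappa_d(\nu) = \nabla^d \Lambda(0) \, . \]

\begin{dfn}
An isotropic log-concave measure satisfies the condition $(S_\rho)$ if
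\[ \|\kappa_d\| \leq d! \, \rho^{d-2} \quad \text{for all $d \geq 3$.} \]
\end{dfn}

In dimension one this is the classical condition of Statulevi\v{c}ius \cite{SS}.

\begin{thm}\label{random}
Let $\mu$ be an isotropic log-concave measure on $\RR^n$, and let $k \leq c_0 n$.
Then $\mu_E$ satisfies $(S_\rho)$ with $\rho = C (k/n)^{1/64}$ for every
$E \in G_{n,k}$ outside a set of measure at most $C/\sqrt{n}$.
\end{thm}

\begin{thm}\label{main}
There exist $c, \rho_0 > 0$ such that if a measure $\nu$ on $\RR^k$ satisfies
$(S_\rho)$ with $0 < \rho \leq \rho_0$, then the conclusions of Theorems
\ref{conc} and \ref{coup} hold for $\nu$ with $\epsilon = \rho^c$.
\end{thm}

Theorems \ref{conc} and \ref{coup} follow at once. The constants $C$, $c$, $c_0$,
$\rho_0$, \dots\ in this paper are universal; $C$ and $c$ may change from line to
line.

Let us explain the argument and its sources. Under $(S_\rho)$, polynomials of low
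degree behave as they do in the Gaussian space. The difficulty is to show that
such polynomials account for all Lipschitz functions, uniformly in the dimension.
For this we prove an inequality of Jackson type (Proposition~\ref{jack}). Its case
of degree zero is the Song--Zhang criterion, and its proof follows their scheme of
iterating an inverse gradient, as presented in \cite{BKL}; the scheme is related
to the higher-order Stein kernels of Fathi \cite{F}. The use of the integration
operator and of Appell polynomials in this context is due to \cite{BK}. From the
Jackson inequality we deduce that the curvature of $\nu$ is almost $1$ in an
integrated sense, which suffices for the semigroup argument of Bakry and Ledoux
\cite{BL}.

We prove Theorem~\ref{random} in Section~\ref{S::rand}. Section~\ref{S::poly}
deals with polynomials, and Sections \ref{S::conc} and \ref{S::coup} contain the
two halves of Theorem~\ref{main}. Section~\ref{S::ex} gives an application to sums
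of independent vectors and shows that $k=o(n)$ is necessary. Four technical
lemmata are proved in Appendix~\ref{S::tech}.

\section{Random marginals}\label{S::rand}

We first express the cumulants in terms of polynomials, and bound them using the
KLS theorem. Then we show that a random projection makes them small.

The Appell tensors $A_d(x)$ of a log-concave measure $\nu$ are the symmetric
tensors defined by
\[ e^{\la z, x \ra - \Lambda(z)} = \sum_{d \geq 0} \la A_d(x), z^{\otimes d} \ra \, . \]
For a symmetric tensor $T$ of order at least $d$, let $A_d[T]$ be the contraction
of $A_d$ with $d$ indices of $T$. It is a polynomial in $x$ of degree at most $d$.
Differentiating and integrating the generating function, we see that
\begin{equation}\label{appell}
A_0[T] = T \, , \qquad \nabla A_d[T] = A_{d-1}[T] \, , \qquad
\int A_d[T] \, d\nu = 0 \qquad (d \geq 1) \, .
\end{equation}
Let $a_d$ be the best constant in $\|A_d[T]\|_{L^2(\nu)} \leq a_d |T|$; it does
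not depend on the order of $T$.

Write a power series as
$F(z,w) = \sum_{p,q} \la F_{p,q} \, w^{\otimes q}, z^{\otimes p} \ra$, with
$F_{p,q}$ symmetric in each of its two groups of indices, and set
\[ [F]_s = \sum_{p,q} \|F_{p,q}\|_\op \, s^{p+q} \, . \]
The coefficients of a product are sums of symmetrised tensor products; hence
$[FF']_s \leq [F]_s [F']_s$. We apply this to
\[ K(z,w) = \int e^{\la z, x \ra - \Lambda(z)} \, e^{\la w, x \ra - \Lambda(w)} \, d\nu(x)
          = e^{\Lambda(z+w) - \Lambda(z) - \Lambda(w)} \, . \]
Apart from $K_{0,0}=1$, only terms with $p,q \geq 1$ occur in $K$ and in $\log K$.
Since $K_{p,q} = \int A_p \otimes A_q \, d\nu$, for these terms
\begin{equation}\label{kernel}
\|K_{p,q}\|_\op \leq a_p a_q \, , \qquad \|K_{d,d}\|_\op = a_d^2 \, , \qquad
(\log K)_{p,q} = \frac{\kappa_{p+q}}{p! \, q!} \, .
\end{equation}

\begin{lemma}\label{cum}
Every isotropic log-concave measure satisfies $\|\kappa_d\| \leq C_0^d \, d!$ for
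$d \geq 2$.
\end{lemma}

\begin{proof}
The KLS theorem and (\ref{appell}) give $a_d \leq R^d$. For $s = 1/(3R)$ we
obtain $[K-1]_s \leq 1/4$, and therefore $[\log K]_s \leq 1$. By (\ref{kernel}),
one can take $C_0 = 3R$.
\end{proof}

Now let $\pi = \pi_E$, where $E$ is uniformly distributed in $G_{n,k}$. The
following lemma is proved in the appendix.

\begin{lemma}\label{proj}
For every symmetric tensor $\psi$ of order $q$ on $\RR^n$,
\[ \EE \, |\pi^{\otimes q} \psi|^2 \leq \left( \frac{4(k+2q)}{n} \right)^{q/2} |\psi|^2 \, . \]
\end{lemma}

To pass from a single tensor to an operator norm without logarithmic losses, we
use the Poincar\'e inequality on the Grassmannian. Regard $G_{n,k}$ as the
manifold of projections of rank $k$, with the Hilbert--Schmidt metric. The
spectral gap of $SO(n)$ (see, e.g., \cite{MS}) implies that
\begin{equation}\label{grass}
\VV F(\pi) \leq \frac{C}{n} \, \EE \, |\nabla F(\pi)|^2 \, .
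\end{equation}

\begin{prop}\label{compress}
If $\kappa$ is a symmetric tensor of order $d \geq 3$ on $\RR^n$ and
$\|\kappa\| \leq 1$, then
\[ \EE \, \|\pi^{\otimes d} \kappa\|^2 \leq C d^2 \, \theta^{(d-2)/8} \, ,
   \qquad \theta = \frac{4(k+2d)}{n} \, . \]
\end{prop}

\begin{proof}
We may assume that $\theta \leq 1$. Fix a splitting $d = p+q$ with
$q \geq p \geq 1$; then $q - 1 \geq \max(1, (d-2)/2)$. Consider the positive
semidefinite operators
\[ M = \kappa \, \pi^{\otimes q} \kappa^* \, , \qquad
   N = \kappa \, \pi^{\otimes (q-1)} \kappa^* \, , \]
acting on tensors of order $p$ and $p+1$, respectively. The squared norm of
$\pi^{\otimes d}\kappa$ for this splitting is at most $\|M\|_\op$. The range of
$\kappa^*$ consists of symmetric tensors, and $|\kappa|^2 \leq n \|\kappa\|^2 \leq n$.
Hence Lemma~\ref{proj} yields
\[ \|\EE M\|_\op \leq \theta^{q/2} \, , \qquad \EE \tr N \leq n \, \theta^{(q-1)/2} \, . \]

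Each entry of $M$ is a polynomial in the matrix $\pi$. By the symmetry of
$\kappa$, its gradient is $q$ times the corresponding $n \times n$ block of $N$.
Moreover, $N \leq \Id$ because $q - 1 \geq 1$, and so $|N|^2 \leq \tr N$. Applying
(\ref{grass}) to every entry of $M$, we get
\[ \EE \, |M - \EE M|^2 \leq \frac{Cq^2}{n} \, \EE \tr N \leq C q^2 \, \theta^{(q-1)/2} \, . \]
Thus $\EE \|M\|_\op \leq C d \, \theta^{(d-2)/8}$. It remains to sum over the
splittings.
\end{proof}

The proposition is useless for very large $d$. However, it is enough to control
finitely many cumulants; this is also proved in the appendix.

\begin{lemma}\label{finite}
Let $\nu$ be an isotropic log-concave measure on $\RR^k$, let $0 < \rho \leq 1$,
and let $D \geq k + \rho^{-2}$ be an even integer. If
$\|\kappa_d\| \leq d! \, \rho^{d-2}$ for $3 \leq d \leq D$, then $\nu$ satisfies
$(S_{C\rho})$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{random}]
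Choose an even $D \in [2\sqrt{kn}, 4\sqrt{kn}]$ and define $\tau$ by
$\tau^{32} = 36\sqrt{k/n}$. If $c_0$ is small, then so is $\tau$. Set
\[ Z_d = \frac{\|\kappa_d(\mu_E)\|}{C_0^d \, d!}
       = \frac{\|\pi^{\otimes d} \kappa_d(\mu)\|}{C_0^d \, d!} \, , \qquad 3 \leq d \leq D \, . \]
By Lemma~\ref{cum} and Proposition~\ref{compress},
$\EE Z_d^2 \leq C_1^2 d^2 \tau^{4(d-2)}$. Also, $Z_d$ is a $d$-Lipschitz function
of $\pi$, so $\VV Z_d \leq Cd^2/n$ by (\ref{grass}). The inequalities of Markov
and Chebyshev give
\[ \PP \left\{ Z_d > 2 C_1 d \, \tau^{d-2} \right\}
   \leq \min \left( \tau^{2(d-2)}, \, \frac{C}{n \, \tau^{2(d-2)}} \right) . \]
The sum over $d$ consists of two geometric series, and is at most $C/\sqrt{n}$.
Outside these events $\|\kappa_d(\mu_E)\| \leq d! \, (C_2\tau)^{d-2}$ for
$3 \leq d \leq D$, where $C_2 \geq 1$. Since
$k + (C_2\tau)^{-2} \leq k + \sqrt{n/k} \leq D$, Lemma~\ref{finite} applies.
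\end{proof}

\section{Polynomials}\label{S::poly}

\begin{dfn}
A probability measure $d\nu = e^{-V} dx$ is called regular if $V$ is smooth and
$\lambda \, \Id \leq \nabla^2 V \leq B \, \Id$ for some $\lambda, B > 0$.
\end{dfn}

Suppose that the law $\nu$ of $Y$ satisfies $(S_\rho)$, $\rho \leq 1/2$. For
$0 < \sigma < 1$, let $\nu^\sigma$ be the law of $(Y + \sigma G)/\sqrt{1+\sigma^2}$,
where $G$ is an independent standard Gaussian vector.

\begin{lemma}\label{reg}
The measure $\nu^\sigma$ is a limit, in total variation and in all moments, of
regular measures that satisfy $(S_{C\rho})$ and $\nabla^2 V \leq 2\sigma^{-2}\,\Id$.
\end{lemma}

\begin{proof}
The measure $\nu^\sigma$ satisfies $(S_\rho)$, and the Hessian of its potential
lies between $0$ and $(1 + \sigma^{-2})\,\Id$. Multiply its density by
$e^{-\lambda |x|^2/2}$, bring the result to isotropic position, and let
$\lambda \to 0$. Each cumulant converges; hence for small $\lambda$
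Lemma~\ref{finite} applies with $2\rho$ in place of $\rho$.
\end{proof}

Let $\nu$ be regular. We write $\la \cdot, \cdot \ra_\nu$ and $\|\cdot\|_\nu$ for
the scalar product and the norm in $L^2(\nu)$, also for tensor fields, and $H^q$
for the Sobolev spaces with respect to $\nu$. For a tensor field $w = (w_l)$ with
first index $l$, set
\[ \nabla^* w = \sum_l (\partial_l V \, w_l - \partial_l w_l) \, , \qquad
   \mathcal{V}(w,w') = \int \sum_{l,r} \partial_l \partial_r V \, \la w_l, w'_r \ra \, d\nu \, . \]
Integration by parts gives Bochner's identity
\begin{equation}\label{boch}
\la \nabla^* w, \nabla^* w' \ra_\nu
   = \sum_{l,r} \la \partial_r w_l, \partial_l w'_r \ra_\nu + \mathcal{V}(w,w') \, .
\end{equation}
By density it holds for $w, w' \in H^1$; in particular, $\nabla^* : H^1 \to L^2$
is bounded. The operator $L = -\nabla^* \nabla$ is essentially self-adjoint on
$C_c^\infty$, and (\ref{boch}) shows that $\|\nabla^2 f\|_\nu \leq \|Lf\|_\nu$ on
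its domain.

Let $\cG_q = \{ \nabla^q u : u \in H^q \}$. By the Poincar\'e lemma and the
Poincar\'e inequality, this is the closed space of all square-integrable symmetric
tensor fields of order $q$ whose distributional gradient is symmetric. Define the
bounded {\em integration operator}
\[ J : \cG_{q+1} \to \cG_q \, , \qquad J \nabla F = F - \int F \, d\nu \, , \]
and let $J^* : \cG_q \to \cG_{q+1}$ be its adjoint. The next lemma is a form of
Bochner's inequality adapted to the spaces $\cG_q$. Inequalities of this kind
drive the proofs of the KLS theorem; we give a complete proof in the appendix.

\begin{lemma}\label{hodge}
If $g \in \cG_q$ and $h = J^* g$, then $h \in H^1$ and
\[ \|\nabla h\|_\nu^2 + \lambda \|h\|_\nu^2 \leq \|g\|_\nu^2 \, . \]
\end{lemma}

\begin{prop}\label{jack}
Let $\nu$ be regular, let $m, q \geq 0$, and set $r = \sup_{d > m} a_d^{1/d}$. For
every $F \in \cG_q \cap H^1$ there is a polynomial field $P \in \cG_q$ of degree
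at most $m$ such that
\[ \|F - P\|_\nu \leq 4r \, \|\nabla F\|_\nu \, . \]
\end{prop}

\begin{proof}
Let $g_0 \in \cG_q$ be a unit vector orthogonal to all the polynomial fields of
degree at most $m$ in $\cG_q$. Put
\[ g_{j+1} = J^* g_j \, , \qquad b_j = \|g_j\|_\nu \, , \qquad
   c_j = \Big| \int g_j \, d\nu \Big| \, . \]
Since $\la F, g_0 \ra_\nu = \la \nabla F, g_1 \ra_\nu$, it suffices to prove that
$b_1 \leq 4r$.

For a constant symmetric tensor $T$ of order $q+j$, (\ref{appell}) gives
$J^j T = A_j[T]$, and so $\la g_j, T \ra_\nu = \la g_0, A_j[T] \ra_\nu$. Hence
$c_j = 0$ for $j \leq m$ and $c_j \leq a_j$ for $j > m$. In either case
$c_j \leq r^j$. By Lemma~\ref{hodge}, for $j \geq 1$
\begin{equation}\label{three}
b_j^2 - c_j^2 = \la g_j, J \nabla g_j \ra_\nu = \la g_{j+1}, \nabla g_j \ra_\nu
   \leq b_{j+1} \sqrt{b_{j-1}^2 - \lambda b_j^2} \, .
\end{equation}

Suppose that $b_1 > 4r$, and let $t_j = b_j/b_{j-1}$. If $t_1, \dots, t_j \geq 2r$,
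then $c_i^2/b_i^2 \leq 4^{-i}$ for $i \leq j$, and (\ref{three}) yields
$t_{i+1} \geq e^{2\lambda r^2} (1 - 4^{-i}) \, t_i$ for these $i$. Since
$\prod_{i \geq 1} (1 - 4^{-i}) \geq 2/3$, we obtain
\[ t_{j+1} \geq 2r \, e^{2 \lambda r^2 j} \, . \]
By induction this holds for all $j$. But Lemma~\ref{hodge} implies that
$t_j \leq \lambda^{-1/2}$, a contradiction.
\end{proof}

Let $\cP_m$ be the space of polynomials of degree at most $m$. The Appell tensors
of $\gamma$ are the Hermite tensors $A^\gamma_d$. Define a linear bijection $U$ of
each $\cP_m$ by
\[ U A^\gamma_d[T] = A_d[T] \, ; \]
on polynomial fields it acts componentwise. By (\ref{appell}), $U$ commutes with
$\nabla$.

From now on $\rho \leq \rho_0$, where $\rho_0$ is sufficiently small, and
\[ m = \lfloor \rho^{-1/3} \rfloor \, . \]

\begin{prop}\label{gram}
Let $\nu$ be regular and satisfy $(S_\rho)$.
\begin{enumerate}
\item For $1 \leq \ell \leq m$, every $F \in \cG_q \cap H^1$ lies within distance
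$50 \, \ell^{-1/2} \|\nabla F\|_\nu$ of a polynomial field in $\cG_q$ of degree at
most $\ell$.
\item For $P, Q \in \cP_{m+1}$,
\begin{equation}\label{isom}
\left| \la UP, UQ \ra_\nu - \la P, Q \ra_\gamma \right|
   \leq C \rho^{1/2} \, \|P\|_\gamma \|Q\|_\gamma \, .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Write $\log K = \la z, w \ra + F$. By (\ref{kernel}) and $(S_\rho)$, for
$\rho s \leq 1/4$
\[ [F]_s \leq \sum_{d \geq 3} (2s)^d \rho^{d-2} \leq 16 \rho s^3 \leq 4 s^2 \, . \]
Therefore $a_d^2 s^{2d} \leq [K]_s \leq e^{5s^2}$. Taking $s = \sqrt{\ell}$, we get
$a_d^{1/d} \leq e^{5/2} \ell^{-1/2}$ for $d > \ell$, and the first statement
follows from Proposition~\ref{jack}.

For the second one, note that $K - e^{\la z,w \ra} = e^{\la z,w \ra} F'$, where
$F' = e^F - 1$, and that $[F']_s \leq C \rho^{1/2}$ for $s = \sqrt{m+1}$. Expand
\[ P = \sum_{p \leq m+1} \sqrt{p!} \, A_p^\gamma[T_p] \, , \qquad
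   Q = \sum_{q \leq m+1} \sqrt{q!} \, A_q^\gamma[T'_q] \, ; \]
then $\|P\|_\gamma^2 = \sum |T_p|^2$, and similarly for $Q$. The kernel of $\gamma$
is $e^{\la z,w \ra}$, so the left side of (\ref{isom}) is at most
\[ \sum_{p,q,j} \frac{\sqrt{(p+j)! \, (q+j)!}}{j!} \, \|F'_{p,q}\|_\op \, |T_{p+j}| \, |T'_{q+j}| \, . \]
The fraction is at most $s^{p+q}$. The Cauchy--Schwarz inequality in $j$ bounds
the sum by $[F']_s \|P\|_\gamma \|Q\|_\gamma$.
\end{proof}

\section{Concentration}\label{S::conc}

A pointwise bound $\nabla^2 V \geq (1-\eta)\,\Id$ would give the Gaussian
isoperimetric inequality, but it fails for measures with exponential tails. We
prove a substitute: the bound holds on average against any vector field that does
not oscillate too fast.

\begin{prop}\label{curv}
Let $\nu$ be regular and satisfy $(S_\rho)$ and $\nabla^2 V \leq 2\rho^{-1/6}\,\Id$.
Then for every vector field $v \in H^1$
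\begin{equation}\label{form}
\mathcal{V}(v,v) \geq (1 - \eta) \, \|v\|_\nu^2 - \eta \, \|\nabla v\|_\nu^2 \, ,
   \qquad \eta = C \rho^{1/12} \, .
\end{equation}
\end{prop}

\begin{proof}
Let $P$ be a polynomial vector field of degree at most $m$, and let
$Q = \la x, P \ra - \operatorname{div} P$ be its Gaussian divergence. Since
$\|\nabla^* UP\|_\nu^2 \geq 2 \la \nabla^* UP, UQ \ra_\nu - \|UQ\|_\nu^2$, the
identity (\ref{boch}) gives
\[ \mathcal{V}(UP,UP) \geq 2 \la UP, U \nabla Q \ra_\nu - \|UQ\|_\nu^2
   - \sum_{l,r} \la U \partial_r P_l, U \partial_l P_r \ra_\nu \, . \]
For $\nu = \gamma$ this is an equality, and both sides equal $\|P\|_\gamma^2$. The
Hermite expansion shows that
\[ \|Q\|_\gamma, \, \|\nabla P\|_\gamma \leq \sqrt{m+1} \, \|P\|_\gamma \, , \qquad
   \|\nabla Q\|_\gamma \leq (m+1) \, \|P\|_\gamma \, . \]
Applying (\ref{isom}) to each term and using $m \rho^{1/2} \leq \rho^{1/6}$, we
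deduce:
\[ \mathcal{V}(UP,UP) \geq (1 - C\rho^{1/6}) \, \|UP\|_\nu^2 \, . \]

Apply the first part of Proposition~\ref{gram}, with $q=0$, to the components of
$v$. It provides $P$ with $\|v - UP\|_\nu \leq C \rho^{1/6} \|\nabla v\|_\nu$. The
seminorm $\mathcal{V}(\cdot,\cdot)^{1/2}$ is at most $2\rho^{-1/12}\|\cdot\|_\nu$;
hence
\[ \mathcal{V}(v,v)^{1/2} \geq (1 - C\rho^{1/6}) \, \|v\|_\nu - C \rho^{1/12} \, \|\nabla v\|_\nu \, , \]
and (\ref{form}) follows.
\end{proof}

Next, we follow Bobkov's functional \cite{Bo} along the semigroup, as in
\cite{BL}. The form of the computation is that of Carlen and Kerce \cite{CK}. We
need one pointwise estimate from \cite[Section 4]{BL}.

\begin{prop*}[Bakry -- Ledoux]
If $V$ is convex and $0 < f < 1$, then $|\nabla \Phi^{-1}(e^{tL} f)|^2 \leq 1/(2t)$
for $t > 0$.
\end{prop*}

\begin{prop}\label{bob}
Under the assumptions of Proposition~\ref{curv}, let $H = \eta^{-1/5}$. Then for
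every Lipschitz function $f$ with $\Phi(-H) \leq f \leq \Phi(H)$
\begin{equation}\label{bobkov}
(1 - 4\sqrt{\eta}) \, I\Big( \int f \, d\nu \Big) \leq \int \big( I(f) + |\nabla f| \big) \, d\nu \, .
\end{equation}
Moreover, the spectral gap of $-L$ is at least $1 - \eta$.
\end{prop}

\begin{proof}
By (\ref{boch}) and (\ref{form}),
$\|Lu\|_\nu^2 \geq (1-\eta) \|\nabla u\|_\nu^2$. This proves the last statement.

In (\ref{bobkov}) we may assume that $f$ is smooth and constant outside a compact
set. Denote
\[ h = \Phi^{-1}(e^{tL} f) \, , \quad \xi = \nabla h \, , \quad S = \nabla^2 h \, , \quad
   W = \sqrt{1 + |\xi|^2} \, , \]
and let $\mathcal{B}(t) = \int \phi(h) W d\nu$. Then $|h| \leq H$, and
$\mathcal{B}(0)$ is at most the right side of (\ref{bobkov}). For
$\mathcal{D} = L - \partial_t$ the chain rule gives
\begin{gather*}
\mathcal{D} h = h |\xi|^2 \, , \qquad \mathcal{D} \phi(h) = - \phi(h) |\xi|^2 \, , \qquad
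\mathcal{D} \xi = \nabla^2 V \, \xi + |\xi|^2 \xi + 2h S\xi \, , \\
\mathcal{D} W = \frac{\la \xi, \mathcal{D}\xi \ra + |S|^2}{W} - \frac{|S\xi|^2}{W^3} \, .
\end{gather*}
In $\mathcal{D}(\phi(h) W)$ the terms containing $h \la S\xi, \xi \ra$ cancel, and
we obtain
\begin{equation}\label{deriv}
- \mathcal{B}'(t) = \int \frac{\phi(h)}{W} \left[ \la \nabla^2 V \, \xi, \xi \ra - |\xi|^2
   + |S|^2 - \frac{|S\xi|^2}{W^2} \right] d\nu \, .
\end{equation}
The integration by parts is legitimate, since $e^{tL}f$ and its first derivatives
are bounded and lie in the domain of $L$. The last two terms in the brackets add
up to at least $|S|^2/W^2$. In particular, $\mathcal{B}' \leq \mathcal{B}$ for all
$t$.

Now apply (\ref{form}) to $v = (\phi(h)/W)^{1/2} \xi$. Since
$\nabla \log (\phi(h)/W) = - h\xi - S\xi/W^2$,
\[ |\nabla v|^2 \leq \frac{\phi(h)}{W} \left( \frac32 |S| + \frac12 |h| |\xi|^2 \right)^2
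   \leq \frac{\phi(h)}{W} \left( 5|S|^2 + H^2 |\xi|^4 \right) . \]
Substituting into (\ref{deriv}), we get
\[ \mathcal{B}'(t) \leq \int \frac{\phi(h)}{W} \left[ \eta |\xi|^2 (1 + H^2 |\xi|^2)
   + \big( 5\eta - W^{-2} \big) |S|^2 \right] d\nu \, . \]
By the Bakry--Ledoux estimate, $|\xi|^2 \leq 1/(2t)$. For $t \geq \sqrt{\eta}$ the
coefficient of $|S|^2$ is therefore negative, and
$\mathcal{B}' \leq \eta \, (1 + H^2/t) \, \mathcal{B}$. Hence, for $t_1 = \eta^{-1/2}$,
\[ \log \frac{\mathcal{B}(t_1)}{\mathcal{B}(0)}
   \leq 2\sqrt{\eta} + \eta H^2 \log \frac{1}{\eta} \leq 3 \sqrt{\eta} \, . \]

On $[\Phi(-H), \Phi(H)]$ we have $|I'| \leq H$ and $I \geq \phi(H)$. Using the
spectral gap and the fact that $H^2$ is much smaller than $t_1$, we conclude:
\[ \mathcal{B}(t_1) \geq \int I(e^{t_1 L} f) \, d\nu
   \geq I\Big( \int f \, d\nu \Big) - H e^{-t_1/2}
   \geq (1 - \sqrt{\eta}) \, I\Big( \int f \, d\nu \Big) \, . \qedhere \]
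\end{proof}

Two more known facts are needed. The first, from \cite{KP}, removes the
smoothing. The second \cite[Lemma 2.3]{SS} gives the lower bound in (\ref{tail}).

\begin{thm*}[Klartag -- Putterman]
Let $Y$ have a log-concave density on $\RR^k$, let $G$ be an independent standard
Gaussian vector, and let $\sigma > 0$. There is a $1$-Lipschitz map of $\RR^k$
that pushes the law of $Y + \sigma G$ forward to the law of $Y$.
\end{thm*}

\begin{thm*}[Rudzkis -- Saulis -- Statulevi\v{c}ius]
Suppose a random variable $Z$ has mean $0$, variance $1$, and cumulants
$|\kappa_d| \leq d! \, \rho^{d-2}$ for $d \geq 3$, where $\rho \leq \rho_0$. Then
\[ \left| \frac{\PP\{Z > t\}}{1 - \Phi(t)} - 1 \right| \leq C \rho \, (1 + t^3) \, ,
   \qquad 0 \leq t \leq \rho^{-1/3} \, . \]
\end{thm*}

\begin{proof}[Proof of (\ref{tail})--(\ref{poin}) in Theorem \ref{main}]
Increase $\rho$ by the constant factor of Lemma~\ref{reg}, and then take
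$\sigma^2 = \rho^{1/6}$. Proposition~\ref{bob} applies to the regular
approximations of $\nu^\sigma$, and both its conclusions pass to the limit. Thus
$\nu^\sigma$ satisfies (\ref{bobkov}) and the Poincar\'e inequality with constant
$(1-\eta)^{-1}$.

Apply (\ref{bobkov}) to $f = u + (1-2u)(1 - \dist(\cdot, A)/t)_+$, where
$u = \Phi(-H)$, and let $t \to 0$. Since $I(u + (1-2u)s) \geq I(s)$,
\[ (\nu^\sigma)^+(A) \geq (1 - 4\sqrt{\eta}) \, I(\nu^\sigma(A)) - \phi(H) \, . \]
By the Klartag--Putterman theorem, $\nu$ is the image of $\nu^\sigma$ under a
$\sqrt{1+\sigma^2}$-Lipschitz map. This gives (\ref{poin}). As
$\phi(H) \leq \sqrt{\eta} \, \phi(H/2)$, it also gives
\[ \nu^+(A) \geq (1 - C\rho^{1/24}) \, I(\nu(A)) \quad
   \text{if $|\Phi^{-1}(\nu(A))| \leq H/2 = c \rho^{-1/60}$,} \]
which implies (\ref{iso}) with $\epsilon = \rho^{1/100}$.

Let $\nu(A) \geq 1/2$. The function $t \mapsto \Phi^{-1}(\nu(A_t))$ is nonnegative
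and nondecreasing, and its derivative is at least $1 - C\rho^{1/24}$ almost
everywhere until it reaches $H/2$. Therefore, for $t \leq 1/\epsilon$,
\[ \frac{\alpha_\nu(t)}{1 - \Phi(t)}
   \leq \frac{1 - \Phi((1 - C\rho^{1/24}) t)}{1 - \Phi(t)}
   \leq \exp \big( C \rho^{1/24} (1 + t^2) \big) \leq 1 + \epsilon \, . \]
For the lower bound, choose a unit vector $\theta$ such that
$\nu\{ \la x, \theta \ra \leq 0 \} \geq 1/2$. Then
$\alpha_\nu(t) \geq \nu\{ \la x, \theta \ra > t \}$, and the
Rudzkis--Saulis--Statulevi\v{c}ius theorem completes the proof.
\end{proof}

\section{Coupling}\label{S::coup}

Let $\nu$ be regular and satisfy $(S_\rho)$. Drive two diffusions by the same
Brownian motion:
\[ dY_t = - \nabla V(Y_t) \, dt + \sqrt{2} \, dB_t \, , \qquad
   dG_t = - G_t \, dt + \sqrt{2} \, dB_t \, . \]
Both drifts are Lipschitz and strictly contracting, so the pair has a stationary
law. Let $(Y,G)$ have this law; it is a coupling of $\nu$ and $\gamma$. We show
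that it approximately realises the map $U$.

\begin{prop}\label{real}
Let $\ell = \lfloor \rho^{-1/36} \rfloor$. For every $P \in \cP_{\ell+1}$,
\[ \EE \, \big( UP(Y) - P(G) \big)^2 \leq C \rho^{1/12} \, \|P\|_\gamma^2 \, . \]
\end{prop}

\begin{proof}
Put $MP(y) = \EE\,[P(G) \mid Y = y]$. Let $e_d$ be the norm of $M - U$ as an
operator from the $d$-th Hermite eigenspace of $L^2(\gamma)$ to $L^2(\nu)$. Clearly
$e_0 = 0$.

Let $1 \leq d \leq m$, and let $P$ be a unit vector in this eigenspace, so that
$\|\nabla P\|_\gamma = \sqrt{d}$. For $f \in C_c^\infty$, It\^o's formula for
$f(Y_t) P(G_t)$ and stationarity give
\[ \la (d - L) f, MP \ra_\nu = 2 \, \la \nabla f, M \nabla P \ra_\nu \, . \]
The identity extends to the domain of $L$. Take $f = (d-L)^{-1} g$ with
$\|g\|_\nu = 1$. Then
\begin{equation}\label{recur}
\la g, (M - U) P \ra_\nu = 2 \, \la \nabla f, (M - U) \nabla P \ra_\nu + \beta(f) \, ,
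\end{equation}
where $\beta(f) = \la \nabla f, U \nabla P \ra_\nu - d \, \la f, UP \ra_\nu$. By
the spectral theorem,
\[ \|f\|_\nu \leq 1 \, , \qquad \|\nabla f\|_\nu \leq \frac{1}{2\sqrt{d}} \, , \qquad
   \|\nabla^2 f\|_\nu \leq \|Lf\|_\nu \leq 1 \, . \]
In particular, the first term on the right side of (\ref{recur}) is at most
$e_{d-1}$.

Apply the first part of Proposition~\ref{gram} to $\nabla f \in \cG_1$, and then
the KLS theorem. We obtain $Q \in \cP_{m+1}$ such that
\[ \|f - UQ\|_\nu + \|\nabla f - \nabla UQ\|_\nu \leq C \rho^{1/6} \, . \]
By (\ref{isom}), $\|Q\|_\gamma + \|\nabla Q\|_\gamma \leq C$ and
$|\beta(f - UQ)| \leq C d \rho^{1/6}$. Since
$\la \nabla Q, \nabla P \ra_\gamma = d \la Q, P \ra_\gamma$, the same inequality
gives $|\beta(UQ)| \leq C d \rho^{1/2}$. Thus $e_d \leq e_{d-1} + C d \rho^{1/6}$.

It follows that the norm of $M - U$ on $\cP_{\ell+1}$ is at most
$C \ell^3 \rho^{1/6} \leq C \rho^{1/12}$. It remains to write
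\[ \EE \, \big( UP(Y) - P(G) \big)^2
   = \|P\|_\gamma^2 - \|UP\|_\nu^2 + 2 \, \la UP, (U - M) P \ra_\nu \]
and to use (\ref{isom}) once more.
\end{proof}

Polynomials are not Lipschitz functions. To return to the latter we use one more
lemma from the appendix.

\begin{lemma}\label{lip}
Let $\nu$ be an isotropic log-concave measure and let $u$ be a polynomial. Then
\[ \inf_{\text{$\psi$ $1$-Lipschitz}} \int |u - \psi| \, d\nu
   \leq C \, \big\| (|\nabla u| - 1)_+ \big\|_{L^2(\nu)} \, . \]
\end{lemma}

\begin{proof}[Proof of (\ref{obs}) in Theorem \ref{main}]
By Lemma~\ref{reg} with $\sigma \to 0$, the measure $\nu$ is a limit in the
Wasserstein metric $W_1$ of regular measures satisfying $(S_{C\rho})$. Gluing the
couplings, we may assume that $\nu$ is regular.

Let $f$ be $1$-Lipschitz, with $\int f d\nu = 0$, and let $f_t = e^{tL} f$. Then
$|\nabla f_t| \leq 1$ by the convexity of $V$, and by the spectral theorem
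\[ \|f - f_t\|_\nu \leq \sqrt{t} \, , \qquad
   \|\nabla^2 f_t\|_\nu \leq \|L f_t\|_\nu \leq 1/\sqrt{t} \, . \]
Take $t = \ell^{-1/2}$, with $\ell$ as in Proposition~\ref{real}. As above,
Proposition~\ref{gram} and the KLS theorem provide $P \in \cP_{\ell+1}$ such that
\[ \|f - UP\|_\nu + \|\nabla f_t - U \nabla P\|_\nu \leq C \ell^{-1/4} \, , \qquad
   \|P\|_\gamma + \|\nabla P\|_\gamma \leq C \, . \]
Applying Proposition~\ref{real} to $P$ and to its partial derivatives, we get
\[ \EE \, (f(Y) - P(G))^2 + \EE \, |\nabla f_t(Y) - \nabla P(G)|^2 \leq C \rho^{1/72} \, . \]
In particular, $\|(|\nabla P| - 1)_+\|_\gamma \leq C \rho^{1/144}$.
Lemma~\ref{lip}, applied to $\gamma$ and $P$, yields a $1$-Lipschitz $g$ with
$\EE \, |f(Y) - g(G)| \leq C \rho^{1/144}$.

The measure $\gamma$ is also regular and satisfies $(S_\rho)$. Hence the same
argument, with the roles of $\nu$ and $\gamma$ exchanged and $U^{-1}$ in place of
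$U$, produces $f$ from $g$.
\end{proof}

\section{Examples}\label{S::ex}

\subsection{Sums of independent vectors}

\begin{cor}\label{sums}
Let $X_1, \dots, X_N$ be independent isotropic log-concave vectors of arbitrary
dimensions, and let $B_1, \dots, B_N$ be linear maps into $\RR^k$ such that
\[ \sum_i B_i B_i^* = \Id \, , \qquad \max_i \|B_i\|_\op \leq \delta \leq c_0 \, . \]
Then the law of $\sum_i B_i X_i$ satisfies the conclusions of Theorems \ref{conc}
and \ref{coup} with $\epsilon = \delta^c$.
\end{cor}

\begin{proof}
The sum is isotropic and log-concave. For $d = p+q$ its cumulant is the operator
$\sum_i B_i^{\otimes p} \, \kappa_d(X_i) \, (B_i^*)^{\otimes q}$. Since
$\sum_i (B_i B_i^*)^{\otimes p} \leq \delta^{2(p-1)} \, \Id$, Lemma~\ref{cum} and
the Cauchy--Schwarz inequality bound its norm by $C_0^d \, d! \, \delta^{d-2}$.
Thus $(S_{C\delta})$ holds, and Theorem~\ref{main} applies.
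\end{proof}

In particular, $(X_1 + \cdots + X_N)/\sqrt{N}$ obeys the central limit theorem in
the sense of (\ref{tail})--(\ref{obs}) with error $N^{-c}$, {\em whatever the
dimension}. (On the line, the convergence of the Poincar\'e constant was studied
by Johnson \cite{J}.) No such statement is possible in total variation: if the
coordinates are independent copies of a fixed non-Gaussian variable, this distance
tends to its maximal value as $k \to \infty$ with $N$ fixed.

For the cube, and for any isotropic product of log-concave measures on the line,
the corollary identifies good subspaces explicitly: it applies to every $E$, with
$\delta = \max_i |\pi_E e_i|$, as soon as this number is small.

\subsection{The exponential measure}

Let the coordinates of $X$ be independent, with density
$e^{-\sqrt{2}|x|}/\sqrt{2}$. Let $E \in G_{n,k}$ be arbitrary. Since
$\tr \pi_E = k$, there is an index $i$ with $|\pi_E e_i|^2 \geq k/n$. The unit
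vector $\theta = \pi_E e_i/|\pi_E e_i|$ lies in $E$ and has
$\theta_i \geq \sqrt{k/n}$. By symmetry,
\[ \alpha_{\mu_E}(t) \geq \PP \{ \la X, \theta \ra > t \}
   \geq \frac12 \, \PP \{ \theta_i X_i > t \} \geq \frac14 \, e^{-t \sqrt{2n/k}} \, . \]
For $t = C\sqrt{n/k}$ this exceeds $2(1 - \Phi(t))$. Hence the range of $t$ in
(\ref{tail}) is at most of order $\sqrt{n/k}$.

Next, take any coupling and any $1$-Lipschitz $g$. If
$\EE \, |\la Y, \theta \ra - g(G)| \leq 1$, then $|\EE g(G)| \leq 1$, and Gaussian
concentration gives
\[ \begin{split}
\EE \, |\la Y, \theta \ra - g(G)|
   &\geq \PP \{ \la Y, \theta \ra > t + 2 \} - \PP \{ g(G) > t + 1 \} \\
   &\geq \frac14 \, e^{-(t+2)\sqrt{2n/k}} - e^{-t^2/2} \, .
\end{split} \]
Taking $t = C\sqrt{n/k}$ again, we see that the error in (\ref{obs}) is at least
$e^{-C' n/k}$. Thus the condition $k = o(n)$ is necessary in both theorems, even
if one is free to choose the subspace.

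\appendix

\section{Proofs of technical lemmata}\label{S::tech}

\begin{proof}[Proof of Lemma \ref{proj}]
Identify symmetric tensors with homogeneous polynomials, allowing complex
coefficients; then $\pi^{\otimes q}\psi = \psi \circ \pi$. If $\psi_1 \psi_2$ has
degree $q$, the tensor norms satisfy
\[ 2^{-q} \, |\psi_1|^2 |\psi_2|^2 \leq |\psi_1 \psi_2|^2 \leq |\psi_1|^2 |\psi_2|^2 \, . \]
The left inequality is Bombieri's \cite{BBEM}, and the right one holds because
symmetrisation is an orthogonal projection.

The operator $\EE \pi^{\otimes q}$ commutes with $O(n)$. Polynomials of degree $q$
split into pairwise inequivalent irreducible spaces, each consisting of the
harmonic polynomials of degree $q-2j$ multiplied by $(x_1^2 + \cdots + x_n^2)^j$.
The operator is scalar on each of them, so it is enough to consider
\[ \psi = \psi_1 \psi_2 \, , \qquad \psi_1 = (x_1^2 + \cdots + x_n^2)^j \, , \qquad
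   \psi_2 = (x_1 + \sqrt{-1} \, x_2)^{q-2j} \, . \]

Let $\beta_s = \EE |\pi e_1|^{2s} = \prod_{i=0}^{s-1} \frac{k+2i}{n+2i}$. We have
$|\psi_1|^2 = \prod_{i=0}^{j-1} \frac{n+2i}{1+2i}$, and the same formula with $k$
in place of $n$ holds for $\psi_1 \circ \pi$. Thus
$|\psi_1 \circ \pi|^2 = \beta_j |\psi_1|^2$. By convexity,
\[ \frac{\EE \, |\psi_2 \circ \pi|^2}{|\psi_2|^2}
   = \EE \left( \frac{|\pi e_1|^2 + |\pi e_2|^2}{2} \right)^{q-2j} \leq \beta_{q-2j} \, . \]
Since $q - j \geq q/2$, we conclude:
\[ \frac{\EE \, |\psi \circ \pi|^2}{|\psi|^2} \leq 2^q \beta_j \beta_{q-2j}
   \leq 2^q \left( \frac{k+2q}{n+2q} \right)^{q-j}
   \leq \left( \frac{4(k+2q)}{n} \right)^{q/2} . \qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma \ref{finite}]
For $z \in \CC^k$ let $\kappa_d(z)$ be the value at $z$ of the polynomial
corresponding to $\kappa_d$; then $|\kappa_d(z)| \leq \|\kappa_d\| \, |z|^d$. Put
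$Q(z) = \sum_{d=2}^D \kappa_d(z)/d!$. For $|z| \leq 1/(2\rho)$ we have
$|Q(z)| \leq 2|z|^2 \leq D/2$. By Cauchy's estimate, the homogeneous part of $e^Q$
of degree $d \geq D$ is at most $e^{D/2}(2\rho|z|)^d \leq (4\rho|z|)^d$.

The Taylor series of $e^Q$ and of the Laplace transform $\mathcal{L}$ of $\nu$
agree up to degree $D$. Hence $\|\la x, \theta \ra\|_{L^D(\nu)} \leq 4\rho D$ for
every real unit vector $\theta$. By the standard comparison of moments of
log-concave variables (a consequence of Borell's lemma),
$\|\la x, \theta \ra\|_{L^d(\nu)} \leq C \rho d$ for all $d \geq D$. Thus the
homogeneous parts of degree $d > D$ of both $\mathcal{L}$ and $e^Q$ are at most
$(C_3 \rho |z|)^d$, where $C_3 \geq 4$. For $|z| \leq 1/(10 C_3 \rho)$ we get
\[ |\mathcal{L}(z) - e^{Q(z)}| \leq 10^{-D} \leq \frac12 \, e^{-D/2} \leq \frac12 \, |e^{Q(z)}| \, . \]

Therefore $\Lambda = \log \mathcal{L}$ is analytic in this ball, and
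$|\Lambda - Q| \leq 1$ there. By Cauchy's estimate,
$|\kappa_d(z)| \leq d! \, (10 C_3 \rho |z|)^d$ for $d > D$. Finally, $|\kappa_d|^2$
equals $\binom{k+d-1}{d}$ times the mean of $|\kappa_d(z)|^2$ over the unit sphere
of $\CC^k$, and $\binom{k+d-1}{d} \leq 4^d$ for $d \geq k$. Hence
$\|\kappa_d\| \leq |\kappa_d| \leq d! \, (20 C_3 \rho)^d \leq d! \, (C\rho)^{d-2}$
for $d > D$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hodge}]
Let $\Pi$ be the orthogonal projection of the square-integrable symmetric fields
of order $q$ onto $\cG_q$. First we prove that
\begin{equation}\label{apriori}
\|\nabla h\|_\nu^2 + \lambda \|h\|_\nu^2 \leq \|\Pi \nabla^* h\|_\nu^2
   \quad \text{for all $h \in \cG_{q+1} \cap H^1$,}
\end{equation}
and then we check that $J^* g \in H^1$.

\paragraph{Step 1: the complement of $\cG_q$.}
Since $\nabla h$ is symmetric, (\ref{boch}) reads
\begin{equation}\label{full}
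\|\nabla^* h\|_\nu^2 = \|\nabla h\|_\nu^2 + \mathcal{V}(h,h) \, .
\end{equation}
This proves (\ref{apriori}) for $q = 0$. For $q \geq 1$ the space $\cG_q$ is the
kernel of the closed operator
\[ (\curl F)_{li\beta} = \partial_l F_{i\beta} - \partial_i F_{l\beta} \, , \]
where $\beta$ stands for $q-1$ indices. Call a field $\Omega_{li\beta}$
{\em admissible} if it is antisymmetric in $l,i$, symmetric in $\beta$, and, when
$q \geq 2$,
\begin{equation}\label{cyc}
\Omega_{lij\beta'} + \Omega_{ijl\beta'} + \Omega_{jli\beta'} = 0 \, .
\end{equation}
Let $\Omega_l$ be the tensor obtained by fixing the first index, and put
\[ S_l = \Sym \Omega_l \, , \qquad (d\Omega)_{rli\beta}
   = \partial_r \Omega_{li\beta} + \partial_l \Omega_{ir\beta} + \partial_i \Omega_{rl\beta} \, . \]
The operator $\curl$ takes values in the closed space of admissible fields
$\Omega \in L^2(\nu)$ with $d\Omega = 0$, and its adjoint maps $\Omega$ to
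$2\nabla^* S$. Consequently, the orthogonal complement of $\cG_q$ is contained in
the closure of the set of fields $\nabla^* S \in L^2(\nu)$ that come from such
$\Omega$.

\paragraph{Step 2: proof of (\ref{apriori}).}
Let $\Omega$ be admissible, smooth and compactly supported. If tensors $Z$, $W$ of
order $q$ are symmetric in their last $q-1$ indices, then
\[ \la \Sym Z, \Sym W \ra = \la Z, W \ra - \frac{q-1}{2q} \, \la Z - Z', W - W' \ra \, , \]
where the prime exchanges the first two indices (for $q=1$ the last term is
absent). By (\ref{cyc}), $(\Omega_l - \Omega_l')_{ij\beta'} = - \Omega_{ijl\beta'}$.
Also, expanding the square $|d\Omega|^2$ shows that
\[ \sum_{l,r} \la \partial_r \Omega_l, \partial_l \Omega_r \ra
   = \frac12 |\nabla \Omega|^2 - \frac16 |d\Omega|^2 \, . \]
Hence, by the Cauchy--Schwarz inequality,
\[ \begin{split}
\sum_{l,r} \la \partial_r S_l, \partial_l S_r \ra
   &= \frac12 |\nabla \Omega|^2 - \frac16 |d\Omega|^2
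      - \frac{q-1}{2q} \sum \partial_r \Omega_{ijl\beta'} \, \partial_l \Omega_{ijr\beta'} \\
   &\geq - \frac16 |d\Omega|^2 \, .
\end{split} \]
Further, $S$ is pointwise orthogonal to every symmetric tensor. Therefore
$\la h, S \ra = 0$ and
$\sum_{l,r} \la \partial_r h_l, \partial_l S_r \ra = \sum_l \la \partial_l h, \partial_l S \ra = 0$.
Now (\ref{boch}) gives
\begin{equation}\label{two}
\mathcal{V}(S,S) \leq \|\nabla^* S\|_\nu^2 + \frac16 \|d\Omega\|_\nu^2 \, , \qquad
\la \nabla^* h, \nabla^* S \ra_\nu = \mathcal{V}(h,S) - \lambda \la h, S \ra_\nu \, .
\end{equation}

The maps $\Omega \mapsto d\Omega$ and $\Omega \mapsto \nabla^* S$ are first-order
operators with constant leading coefficients. Cutting off and mollifying, we
extend (\ref{two}) to the fields $\Omega$ of Step~1. The form
$\mathcal{V} - \lambda \la \cdot, \cdot \ra_\nu$ is nonnegative and is dominated by
$\mathcal{V}$; so for these fields
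\[ \la \nabla^* h, \nabla^* S \ra_\nu^2
   \leq \big( \mathcal{V}(h,h) - \lambda \|h\|_\nu^2 \big) \, \|\nabla^* S\|_\nu^2 \, . \]
By Step~1,
$\|\nabla^* h - \Pi \nabla^* h\|_\nu^2 \leq \mathcal{V}(h,h) - \lambda \|h\|_\nu^2$.
Subtracting this from (\ref{full}), we obtain (\ref{apriori}).

\paragraph{Step 3: regularity.}
Let $h = J^* g = \nabla^{q+1} u$, where $u \in H^{q+1}$, and let
$\bar{g} = g - \int g \, d\nu$. By the definition of $J^*$,
\begin{equation}\label{weak}
\la \nabla^{q+1} u, \nabla^{q+1} \psi \ra_\nu = \la \bar{g}, \nabla^q \psi \ra_\nu
   \quad \text{for $\psi \in H^{q+1}$.}
\end{equation}
This is an elliptic equation of order $2q+2$ with smooth coefficients and right
side in $H^{-q}_{\mathrm{loc}}$; hence $u \in H^{q+2}_{\mathrm{loc}}$.

Let $\chi = \chi_0(\cdot/s)$, where $s \geq 1$ and $\chi_0 \in C_c^\infty$ equals
$1$ near the origin. The commutator $\mathcal{R} = [\nabla^{q+1}, \chi]$ has order
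$q$, and its coefficients and their derivatives are bounded uniformly in $s$. By
(\ref{weak}),
\[ \la \nabla^{q+1}(\chi u), \nabla^{q+1} \psi \ra_\nu
   = \la \bar{g}, \nabla^q (\chi \psi) \ra_\nu - \la h, \mathcal{R} \psi \ra_\nu
     + \la \nabla^* \mathcal{R} u, \nabla^q \psi \ra_\nu \, . \]
This is at most $M \|\psi\|_{H^q}$, with $M$ independent of $s$. The left side
does not change if we subtract from $\psi$ a polynomial of degree less than $q$.
By the Poincar\'e inequality, it is therefore at most $M' \|\nabla^q \psi\|_\nu$.
The fields $\nabla^q \psi$ are dense in $\cG_q$, so
$\|\Pi \nabla^* \nabla^{q+1}(\chi u)\|_\nu \leq M'$. By (\ref{apriori}),
$\|\nabla^{q+2}(\chi u)\|_\nu \leq M'$. Letting $s \to \infty$, we see that
$h \in H^1$.

Now (\ref{weak}) says that $\Pi \nabla^* h = \bar{g}$, and the lemma follows from
(\ref{apriori}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lip}]
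By the Hahn--Banach theorem, it suffices to find, for every function $h$ with
$|h| \leq 1$, a $1$-Lipschitz $\psi$ such that
$\int (u - \psi) h \, d\nu \leq C \|w\|_{L^2(\nu)}$, where $w = (|\nabla u| - 1)_+$.
If $\int h \, d\nu \neq 0$, a constant will do. Assume that $\int h \, d\nu = 0$.

For $p > 1$, consider the optimal transport plan from $h_- \nu$ to $h_+ \nu$ for
the cost $|x-y|^p$. Since $\nu$ is log-concave, the functionals
$\omega \mapsto \int (d\omega/d\nu)^s d\nu$, $s > 1$, are convex along the
corresponding displacement interpolation \cite[Section 9.4]{AGS}. Letting
$s \to \infty$, we see that the image of the plan under
$(x,y) \mapsto (1-t)x + ty$ is at most $\nu$ for every $t \in [0,1]$. A weak limit
point $\Gamma$ of these plans as $p \downarrow 1$ has the same property, and is
optimal for the cost $|x-y|$.

By Kantorovich duality there is a $1$-Lipschitz $\psi$, which we take of mean
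zero, such that $\psi(y) - \psi(x) = |y-x|$ for $\Gamma$-almost every $(x,y)$.
Then $\int |y-x|^2 d\Gamma \leq 2 \int \psi^2 |h| \, d\nu \leq 2R^2$ by the KLS
theorem. Hence
\[ \begin{split}
\int (u - \psi) h \, d\nu &= \int \big( u(y) - u(x) - |y-x| \big) \, d\Gamma \\
   &\leq \int_0^1 \!\! \int w\big( (1-t)x + ty \big) \, |y-x| \, d\Gamma \, dt
   \leq \sqrt{2} \, R \, \|w\|_{L^2(\nu)} \, ,
\end{split} \]
as required.
\end{proof}

\end{document}
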